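\documentclass[a4paper]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\title{Bounds for the Chv\'atal Rank of Lattice-Free Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\T}{^{\top}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
A compact convex set in $\R^n$ without integer points becomes empty after finitely many rounds of Chv\'atal--Gomory cuts. Cook, Coullard and Tur\'an showed in 1987 that the number of rounds is bounded in terms of $n$ alone. Their method gives the bound $n^{O(n)}$, while the classical examples need $n$ rounds. We prove that the worst case is $n^{2+o(1)}$. The upper bound comes from a relation between the volume and the lattice widths of a lattice-free set, and the lower bound comes from ellipsoids. As a consequence, the Chv\'atal rank of an integer matrix is polynomial in its number of columns and its largest subdeterminant.
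\end{abstract}

\noindent\emph{Mathematics Subject Classification (2020):} Primary: 90C10; Secondary: 52C07, 11H06, 52A23

\smallskip
\noindent\emph{Key words and phrases:} Chv\'atal rank; covering radius; cutting plane; lattice-free set; lattice width; mean width

\section{Introduction}

We study the number of rounds of cutting planes needed to certify that a convex set has no integer point. Let $K\subseteq\R^n$ be a compact convex set or a rational polyhedron, with support function $h(K,a):=\sup\{a\T x:x\in K\}$. We call $K$ \emph{lattice-free} if $K\cap\Z^n=\emptyset$. Thus, in contrast to \cite{AW}, integer points on the boundary are excluded too. The \emph{lattice width} of $K$ is the infimum of $h(K,a)+h(K,-a)$ over the non-zero $a\in\Z^n$. The \emph{Chv\'atal--Gomory closure} of $K$ is
\[
K':=\{x\in\R^n : a\T x\le\lfloor h(K,a)\rfloor\ \text{for all } a\in\Z^n\},
\]
with $\emptyset':=\emptyset$. Put $K^{(0)}:=K$ and $K^{(s+1)}:=(K^{(s)})'$. The \emph{Chv\'atal rank} of $K$ is the least $s$ for which $K^{(s)}=\conv(K\cap\Z^n)$. We write $t(n)$ for the largest Chv\'atal rank of a lattice-free compact convex set in $\R^n$.

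Our main result, Theorem~\ref{main}, says that $t(n)=n^{2+o(1)}$. To the best of our knowledge, neither a subexponential upper bound nor a superlinear lower bound was known. The function $t(n)$ also matters for polyhedra that do contain integer points, because a valid inequality can be tightened by one unit once a lattice-free face has been removed; see \cite[Chapter~23]{Sch} and Corollary~\ref{matrix}.

One step of our proof resembles the passage between area and lattice width that Averkov and Wagner \cite{AW} worked out in the plane, building on Kannan and Lov\'asz \cite{KL}. It has two parts. First, a lattice-free set has small area unless it is close to a split. Second, small area yields an integer direction of small width, through the difference body and polarity. In higher dimensions the first part is supplied by a theorem of Reis and Rothvoss \cite{RR}. For the second we prove an averaged version, which gives a whole lattice of directions in which the set is thin. We then apply this step to all lattice sections of $K$ at once and record the outcome in concave functions on $K$. In this way the widths of successive sections are added, whereas the classical induction multiplies them.

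Section~\ref{results} states the results and compares them with earlier work. Section~\ref{prelim} collects the tools taken from the literature. The concave functions are constructed in Section~\ref{aux}. The upper bounds are proved in Section~\ref{upper} and the lower bounds in Section~\ref{lower}.

\section{Results}\label{results}

Triangles in the plane can have arbitrarily large Chv\'atal rank. Cook, Coullard and Tur\'an discovered that this cannot happen in the absence of integer points.

\begin{theorem}[\cite{CCT}; see also {\cite[Theorem~23.3]{Sch}}]
The Chv\'atal rank of a lattice-free rational polyhedron in $\R^n$ is bounded by a function of $n$.
\end{theorem}

Their proof chooses a direction of small lattice width and removes the lattice hyperplane sections in that direction one after another. The resulting bound is essentially the product of the flatness constants of the dimensions $1,\dots,n$; see also \cite{DT}. The flatness constant is now known to be $O(n\sqrt{\log n})$ \cite{LRR}. Since it is at least $n$, however, the product has order $n^{\Theta(n)}$.

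More is known inside the cube $[0,1]^n$. There a lattice-free polytope has rank at most $n$ \cite{BEHS}, and this value is attained \cite{CCH}. Arbitrary polytopes in the cube have rank $O(n^2\log n)$ \cite{ES}. Rank $\Omega(n^2)$ occurs \cite{RS}, necessarily for polytopes containing integer points.

The next theorem determines the exponent of $t(n)$.

\begin{theorem}\label{main}
As $n\to\infty$, one has
\begin{align}
t(n)&=O(n^2\log^{14}n),\label{up}\\
t(n)&\ge n^{2-o(1)}.\label{low}
\end{align}
In addition, the following hold for every $n$.
\begin{enumerate}[I.]
\item Every lattice-free rational polyhedron in $\R^n$, bounded or not, has Chv\'atal rank at most $t(n)$.
\item The value $t(n)$ is attained by a lattice-free rational polytope.
\end{enumerate}
\end{theorem}

The exponent of the logarithm has not been optimized, and we do not know whether $t(n)=\Theta(n^2)$. The bound \eqref{low} is derived from a statement in which the dimension does not appear.

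\begin{theorem}\label{ellipsoid}
For every $\varepsilon>0$ there is a number $w_0$ with the following property. If $w\ge w_0$ and $K$ is an ellipsoid of lattice width at least $2w$ in a space $\R^d$ of any dimension, then the center of $K$ belongs to $K^{(s)}$ for all $s\le w^{2-\varepsilon}$.
\end{theorem}

Cook, Gerards, Schrijver and Tardos \cite{CGST} bounded the Chv\'atal rank of $\{x:Ax\le b\}$ independently of $b$. Their bound is a function of $n$ and of the largest subdeterminant $\Delta$ of $A$, with $n$ in the exponent of $\Delta$. Theorem~\ref{main} leads to a polynomial bound.

\begin{corollary}\label{matrix}
Let $A$ be an integer matrix with $n$ columns whose square submatrices all have determinant at most $\Delta\ge1$ in absolute value. Then, for every rational $b$, the Chv\'atal rank of $\{x\in\R^n:Ax\le b\}$ is
\[
O\big(t(n)\,n^4\Delta^2\log(2n\Delta)\big).
\]
\end{corollary}

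\section{Preliminaries}\label{prelim}

The origin is denoted by $o$, the Euclidean norm by $|\cdot|$ and its unit ball by $B$. A \emph{convex body} is a compact convex set with non-empty interior in the space under consideration. The difference body of $K$ is $DK:=K-K$.

A sublattice $L$ of a lattice $\Lambda$ is \emph{primitive} if $L=\Lambda\cap\lin L$. The zero lattice has determinant $1$. Let $L\subseteq\Z^n$ be primitive and $V:=L^\perp$. Then the dual of the lattice $\Z^n\cap V$ is the orthogonal projection of $\Z^n$ onto $V$. Moreover, $y+V$ contains an integer point if and only if $b\T y\in\Z$ for all $b\in L$. In that case we call $y+V$ a \emph{lattice flat}.

The closure is monotone under inclusion. For compact convex $K$, the set $K'$ is a compact convex subset of $K$. If $K$ lies in a lattice flat, then its closure computed within the flat is contained in $K'$, since $a\T x$ is integral on the lattice points of the flat for every $a\in\Z^n$. In particular, $t(n)$ is non-decreasing.

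The \emph{covering radius} of a convex body $C\subseteq\R^d$ with respect to a lattice $\Lambda$ of rank $d$ is $\mu(C,\Lambda):=\min\{\mu\ge0:\mu C+\Lambda=\R^d\}$. If $C\cap\Lambda=\emptyset$, then $\mu(C,\Lambda)\ge1$. We use the following two theorems, in which $c\ge1$ is a suitable absolute constant and logarithms are to base $2$.

\begin{theorem}[Reis and Rothvoss \cite{RR}]\label{rr}
For every convex body $C\subseteq\R^d$ and every lattice $\Lambda$ of rank $d$,
\[
\mu(C,\Lambda)\le c\log^3(2d)\,\max_\pi\left(\frac{\det\pi(\Lambda)}{\vol\pi(C)}\right)^{1/\rk\pi},
\]
where $\pi$ ranges over the non-zero orthogonal projections for which $\pi(\Lambda)$ is a lattice.
\end{theorem}

\begin{theorem}[Figiel and Tomczak-Jaegermann, Pisier; see {\cite[Chapter~6]{AGM}}]\label{urysohn}
Let $C\subseteq\R^p$ be an $o$-symmetric convex body and $g$ a standard Gaussian vector in $\R^p$. Then there is a linear map $S$ of determinant $1$ with
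\[
\E h(C,Sg)\le c\,p\log(2p)\,\vol(C)^{1/p}.
\]
\end{theorem}

We also need four classical facts; the first three can be found in \cite{Gru}.
\begin{enumerate}[(a)]
\item The \emph{Rogers--Shephard inequality} gives $\vol(DC)\le4^p\vol(C)$ for convex bodies $C\subseteq\R^p$.
\item By \emph{Minkowski's first theorem}, a lattice of rank $k$ whose non-zero vectors have length at least $w$ has determinant at least $(w/\sqrt k)^k$.
\item By the \emph{Minkowski--Hlawka theorem}, $\R^n$ contains a lattice of determinant $1$ whose non-zero vectors have length at least $\frac12\vol(B)^{-1/n}$.
\item By \emph{Banaszczyk's transference theorem} \cite{Ban}, the dual of a lattice as in (b) has Euclidean covering radius at most $k/(2w)$.
\end{enumerate}

The next proposition is folklore. It enters the proofs of both bounds.

\begin{proposition}\label{cover}
Let $\Gamma$ be a lattice spanning a space $E$, and let $C\subseteq E$ be an $o$-symmetric convex body with $C+\Gamma=E$.
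\begin{enumerate}[I.]
\item For every coset $N$ of $\Gamma$ in $E$ and every linear function $\ell$ on $E$, there is a point $u\in N\cap2C$ with $\ell(u)\le0$. Equivalently, $o\in\conv(N\cap2C)$.
\item The set $\Gamma\cap2C$ generates $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p\in C$ minimize $\ell$ on $C$. Since $C+N=E$, we can write $p=q+u$ with $q\in C$ and $u\in N$. Then $u=p-q\in2C$ and $\ell(u)\le0$. This proves Part~I.

Let $\Gamma_0$ be the group generated by $\Gamma\cap2C$. As $N$ runs through the cosets of $\Gamma_0$ in $\Gamma$, the sets $C+N$ form a locally finite cover of $E$ by pairwise disjoint closed sets. Since $E$ is connected, there is only one coset.
\end{proof}

\section{Auxiliary results on Gaussian widths}\label{aux}

In this section and the next, $n$ is fixed and
\[
\kappa:=c\log^3(2n),\qquad \beta:=2ec\,\kappa^2\log(2n),\qquad \sigma:=400\,n\beta,\qquad \theta:=2\sigma\beta+1.
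\]
Let $\Gamma$ be a lattice and $g$ a centered, non-degenerate Gaussian vector in $\lin\Gamma$. We say that $g$ is \emph{adapted} to $\Gamma$ if $C+\Gamma=\lin\Gamma$ for every convex body $C\subseteq\lin\Gamma$ with $\Pr(g\in C)\ge\frac12$.

The first lemma carries out the passage from volume to widths. The sublattice in its proof is chosen in the manner of the canonical filtration \cite{Gra}.

\begin{lemma}\label{block}
Let $1\le d\le n$ and let $X\subseteq\R^d$ be a non-empty lattice-free compact convex set. Then there are a primitive sublattice $\Gamma\subseteq\Z^d$ of some rank $k\ge1$ and a Gaussian vector $g$ adapted to $\Gamma$ such that $\E h(X,g)\le\beta k$.
\end{lemma}

\begin{proof}
After enlarging $X$ slightly, we may assume that it is a convex body. Since $\mu(X,\Z^d)\ge1$, Theorem~\ref{rr} gives a projection $\pi$ onto a space $W$ of dimension $p\ge1$ with $\vol\pi(X)\le\kappa^p\det\pi(\Z^d)$. The dual of $\pi(\Z^d)$ is $M:=\Z^d\cap W$.

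Let $a_1,\dots,a_p$ be a basis of $M$, and let $Y\subseteq\R^p$ be the image of $X$ under $x\mapsto(a_i\T x)_{i=1}^p$. Then $\vol(Y)\le\kappa^p$, and so $\vol(DY)^{1/p}\le4\kappa$. We apply Theorem~\ref{urysohn} to $DY$ and use $h(DY,u)=h(Y,u)+h(Y,-u)$. This yields a scalar product on $W$ for which $\det M=1$ and whose standard Gaussian vector $g_W$ satisfies
\begin{equation}\label{gw}
\E h(X,g_W)\le2c\kappa\,p\log(2n).
\end{equation}
For the rest of the proof, determinants, volumes and projections in $W$ refer to this scalar product.

Put $\gamma_j:=j!\,(e/p)^j$. Choose a primitive sublattice $\Gamma\subseteq M$ minimizing $\det\Gamma/\gamma_{\rk\Gamma}$. The ratio equals $1$ for the zero lattice and is less than $1$ for $M$. Hence $k:=\rk\Gamma\ge1$. Let $\rho:=ek/p$. If $\Gamma_0\subseteq\Gamma$ is primitive of rank $k-q$, minimality gives
\begin{equation}\label{quot}
\frac{\det\Gamma}{\det\Gamma_0}\le\frac{\gamma_k}{\gamma_{k-q}}\le\rho^q.
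\end{equation}

Let $g$ be $\kappa\rho$ times the orthogonal projection of $g_W$ onto $\lin\Gamma$. By Jensen's inequality and \eqref{gw},
\[
\E h(X,g)\le\kappa\rho\,\E h(X,g_W)\le\beta k.
\]

To see that $g$ is adapted, let $C\subseteq\lin\Gamma$ be a convex body with $\Pr(g\in C)\ge\frac12$. Let $\pi_0$ be an orthogonal projection of $\lin\Gamma$ of rank $q\ge1$ such that $\pi_0(\Gamma)$ is a lattice. By \eqref{quot}, $\det\pi_0(\Gamma)\le\rho^q$. The density of $\pi_0(g)$ is at most $(\sqrt{2\pi}\,\kappa\rho)^{-q}$, so
\[
\vol\pi_0(C)\ge\tfrac12(\sqrt{2\pi}\,\kappa\rho)^q\ge(\kappa\rho)^q.
\]
Theorem~\ref{rr} now gives $\mu(C,\Gamma)\le1$.
\end{proof}

We next combine several lattices of this kind. Consider a chain
\[
\{o\}=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_m
\]
of primitive sublattices of $\Z^n$, where $m\ge0$. Put $V_j:=L_j^\perp$. For $j\ge1$ let $\Gamma_j$ be the orthogonal projection of $L_j$ onto $V_{j-1}$, and let $E_j:=\lin\Gamma_j$. Then $V_{j-1}$ is the orthogonal sum of $E_j$ and $V_j$. A \emph{frame} is such a chain together with Gaussian vectors $g_j$ adapted to $\Gamma_j$ for $j=1,\dots,m$.

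Fix a non-empty compact convex set $K\subseteq\R^n$ and a frame. For $x\in K$ let $K_j(x):=(K-x)\cap V_j$, and define
\[
\varphi_j(x):=\E h\big(K_{j-1}(x),g_j\big),\qquad
\psi_j(x):=\inf_{b\in E_j}\E h\big(K_{j-1}(x),b+\sigma g_j\big).
\]
Gaussian smoothing of a support function, as in $\psi_j$, is a known device in online optimization \cite{ALST}. The \emph{potential} of the frame is the function
\begin{equation}\label{pot}
f(x):=\sum_{j=1}^m\big(\psi_j(x)+\sigma\varphi_j(x)\big)+\theta\,(n-\rk L_m).
\end{equation}

For fixed $a$, the function $x\mapsto h(K_{j-1}(x),a)$ is non-negative, concave and upper semicontinuous on $K$, and it is at most $|a|$ times the diameter of $K$. Consequently $\varphi_j$, $\psi_j$ and $f$ are non-negative, bounded, concave and upper semicontinuous. Taking $b=o$ shows that $\psi_j\le\sigma\varphi_j$.

For $v\in K_{j-1}(x)$ we have $K_{j-1}(x+v)=K_{j-1}(x)-v$. Therefore $\varphi_j(x+v)=\varphi_j(x)$ and
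\begin{equation}\label{shift}
\psi_j(x+v)=\inf_{b\in E_j}\Big(\E h\big(K_{j-1}(x),b+\sigma g_j\big)-b\T v\Big).
\end{equation}
It follows that $f$ is constant on $K\cap(x+V_m)$.

The \emph{excesses} of $a\in\R^n$ at $x\in K$ are the numbers
\[
\xi_j(a):=\max_{v\in K_j(x)}\big(f(x+v)-f(x)-a\T v\big),\qquad j=0,\dots,m.
\]
They measure how far $a$ is from being a supergradient of $f$ on the successive sections through $x$. The function $\xi_j$ is convex and depends only on the projection of $a$ onto $V_j$. Also, $\xi_0\ge\dots\ge\xi_m\ge0$ and $\xi_m(o)=0$. We put
\[
\varepsilon_j:=8\varphi_j(x)/\sigma.
\]

\begin{lemma}\label{smooth}
Let $x\in K$, $a\in\R^n$ and $1\le j\le m$.
\begin{enumerate}[I.]
\item Every coset of $\Gamma_j$ in $E_j$ contains a vector $u$ with $\xi_{j-1}(a+u)\le\xi_{j-1}(a)+\varepsilon_j$.
\item The lattice $\Gamma_j$ is generated by its vectors $u$ that satisfy
\[
\xi_{j-1}(a+u)+\xi_{j-1}(a-u)\le2\xi_{j-1}(a)+\varepsilon_j.
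\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi:=\xi_{j-1}$, $X:=K_{j-1}(x)$ and $g:=g_j$. We first show that
\begin{equation}\label{heat}
\E\xi(a+2g)\le\xi(a)+\varepsilon_j/4.
\end{equation}
Let $\tilde g$ be an independent copy of $g$. Choose $v=v(\tilde g)\in X$ measurably so that it attains the maximum defining $\xi(a+2\tilde g)$. Put $\bar v:=\E v\in X$.

For $b\in E_j$, use $b-2\tilde g$ in the infimum \eqref{shift}. The vector $\sigma g-2\tilde g$ has the distribution of $\sqrt{\sigma^2+4}\,g$, and $\sqrt{\sigma^2+4}-\sigma\le2/\sigma$. Since $h(X,\cdot)$ is sublinear, we obtain
\begin{align*}
\E\big(\psi_j(x+v)-2\tilde g\T v\big)
&\le\E h\big(X,b+\sqrt{\sigma^2+4}\,g\big)-b\T\bar v\\
&\le\E h(X,b+\sigma g)-b\T\bar v+2\varphi_j(x)/\sigma.
\end{align*}
The infimum of the right-hand side over $b$ is $\psi_j(x+\bar v)+\varepsilon_j/4$. Jensen's inequality for the concave function $f-\psi_j$ now gives
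\[
\E\xi(a+2\tilde g)\le f(x+\bar v)-f(x)-a\T\bar v+\varepsilon_j/4,
\]
and \eqref{heat} follows.

The function $Z(u):=\xi(a+2u)+\xi(a-2u)-2\xi(a)$ on $E_j$ is even, convex and non-negative. By \eqref{heat}, $\E Z(g)\le\varepsilon_j/2$. Hence $\Pr(Z(g)\le\varepsilon_j)>\frac12$. Intersecting $\{Z\le\varepsilon_j\}$ with a large ball, we get an $o$-symmetric convex body $C$ with $\Pr(g\in C)\ge\frac12$. As $g$ is adapted, $C+\Gamma_j=E_j$.

Every $u\in2C$ satisfies the inequality of Part~II, so that part follows from Proposition~\ref{cover}.II. For Part~I, let $z$ be a subgradient of $\xi$ at $a$. By Proposition~\ref{cover}.I, the given coset contains $u\in2C$ with $z\T u\le0$. Then $\xi(a-u)\ge\xi(a)$, and therefore $\xi(a+u)\le\xi(a)+\varepsilon_j$.
\end{proof}

Rounding along the chain, as in Babai's nearest plane method \cite{Bab}, lifts an approximate integer supergradient from a section to the whole of $K$.

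\begin{lemma}\label{lift}
Let $x\in K$, $a\in\Z^n$, $0\le j\le m$ and $\eta>0$. Then there is a vector $\hat a\in a+L_j$ with
\[
\xi_0(\hat a)\le\xi_j(a)+\varepsilon_1+\dots+\varepsilon_j+\eta.
\]
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. The expression $f(x+v)-f(x)-(a+b)\T v$ is affine in $b\in E_j$. It is concave and upper semicontinuous in $v$ on the compact convex set $K_{j-1}(x)$. Its infimum over $b$ is $-\infty$ unless $v\in V_j$. The minimax theorem thus yields
\[
\inf_{b\in E_j}\xi_{j-1}(a+b)=\xi_j(a).
\]
Choose $b\in E_j$ with $\xi_{j-1}(a+b)\le\xi_j(a)+\eta/2$. Apply Lemma~\ref{smooth}.I to the vector $a+b$ and the coset $\Gamma_j-b$. This gives $u\in\Gamma_j$ with
\[
\xi_{j-1}(a+u)\le\xi_j(a)+\varepsilon_j+\eta/2.
\]
If $l\in L_j$ projects to $u$, then $\xi_{j-1}(a+l)=\xi_{j-1}(a+u)$. It remains to apply the induction hypothesis to $a+l$, $j-1$ and $\eta/2$.
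\end{proof}

\section{Proofs for arbitrary sets}\label{upper}

The main step is to show that two rounds of cuts raise the lower bound on all potentials by a constant.

\begin{lemma}\label{step}
Let $K\subseteq\R^n$ be a non-empty lattice-free compact convex set, let $\delta:=\frac1{15}$ and let $0\le\tau\le n\theta$. If the potential of every frame is at least $\tau$ on $K^{(s)}$, then the potential of every frame is at least $\tau+\delta$ on $K^{(s+2)}$.
\end{lemma}

\begin{proof}
All potentials are those defined by the original set $K$. Suppose that $f(x)<\tau+\delta$ for the potential $f$ of some frame and some $x\in K^{(s+2)}$. By \eqref{pot}, at every point where $f\le n\theta+1$ we have
\begin{equation}\label{small}
\varepsilon_1+\dots+\varepsilon_m\le\frac{8(n\theta+1)}{\sigma^2}\le\frac{24n\beta}{\sigma}<\delta.
\end{equation}

\emph{Step 1: we replace $x$ by a point of $K^{(s+1)}$ on an integer hyperplane.}
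Apply Lemma~\ref{lift} at $x$ to the vector $o$ with $j=m$. By \eqref{small}, it gives $a\in\Z^n$ with $\xi_0(a)\le\delta$. Thus
\begin{equation}\label{majx}
f(z)\le\tau+2\delta+a\T(z-x)\qquad\text{for all } z\in K.
\end{equation}
Since $f\ge\tau$ on $K^{(s)}$, we have $a\T z\ge a\T x-2\delta$ on $K^{(s)}$. Hence $a\T z\ge q:=\lceil a\T x-2\delta\rceil$ on $K^{(s+1)}$.

If this inequality were strict on the whole compact set $K^{(s+1)}$, the next round would give $a\T x\ge q+1>a\T x$. So there is a point $y\in K^{(s+1)}$ with $a\T y=q\le a\T x$. From \eqref{majx} we get
\begin{equation}\label{majy}
f(z)\le\tau+2\delta+a\T(z-y)\qquad\text{for all } z\in K.
\end{equation}
In particular, $\tau\le f(y)\le\tau+2\delta$.

From now on, $\xi_j$ and $\varepsilon_j$ are taken at the point $y$. The estimate \eqref{small} holds there, and \eqref{majy} shows that $\xi_0(a)\le2\delta$.

\emph{Step 2: $b\T y\in\Z$ for all $b\in L_m$.}
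We prove this for $L_0,L_1,\dots,L_m$ in turn. Assume that it holds for $L_{j-1}$. By Lemma~\ref{smooth}.II and the non-negativity of $\xi_{j-1}$, the lattice $L_j$ is generated by $L_{j-1}$ together with vectors $b\in L_j$ for which
\[
\xi_{j-1}(a\pm b)\le4\delta+\varepsilon_j.
\]
Fix such a vector $b$. By Lemma~\ref{lift} and \eqref{small}, there are $a_\pm\in a\pm b+L_{j-1}$ with $\xi_0(a_\pm)\le5\delta$. For $z\in K^{(s)}$ this implies
\[
a_\pm\T(z-y)\ge f(z)-f(y)-5\delta\ge-7\delta.
\]
As $y\in K^{(s+1)}$, we conclude that $a_\pm\T y\ge\lceil a_\pm\T y-7\delta\rceil$. In other words, the fractional parts of $a_+\T y$ and $a_-\T y$ are at most $7\delta$.

By $a\T y\in\Z$ and the assumption on $L_{j-1}$, these are the fractional parts of $b\T y$ and $-b\T y$. If $b\T y$ were not an integer, they would add up to $1>14\delta$. Hence $b\T y\in\Z$.

\emph{Step 3: the frame can be extended so that its potential at $y$ is below $\tau$.}
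By Step~2, $y+V_m$ is a lattice flat. It is not a single point, because $y\in K$ and $K$ is lattice-free. Apply Lemma~\ref{block} to $K\cap(y+V_m)$ within this flat. We obtain a primitive sublattice $\Gamma_{m+1}$, of rank $k\ge1$, of the projection of $\Z^n$ onto $V_m$, and an adapted Gaussian vector $g_{m+1}$ with
\[
\E h\big(K_m(y),g_{m+1}\big)\le\beta k.
\]
Here we used that this expectation is invariant under translations of the set.

Let $L_{m+1}$ be the preimage of $\Gamma_{m+1}$ in $\Z^n$. Appending $L_{m+1}$ and $g_{m+1}$ gives a frame. Since $\psi_{m+1}\le\sigma\varphi_{m+1}$, its potential at $y$ is at most
\[
f(y)+2\sigma\beta k-\theta k=f(y)-k\le\tau+2\delta-1<\tau.
\]
This contradicts the hypothesis, because $y\in K^{(s)}$.
\end{proof}

\begin{proof}[Proof of \eqref{up} and of Parts I and II of Theorem~\ref{main}]
Let $K$ be as in Lemma~\ref{step}. All potentials are non-negative on $K$. Applying the lemma $\lfloor15n\theta\rfloor+1$ times, we find that all potentials exceed $n\theta$ on $K^{(s)}$ for $s:=2\lfloor15n\theta\rfloor+2$. The frame with $m=0$ has the constant potential $n\theta$. Hence $K^{(s)}=\emptyset$, and
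\[
t(n)\le30n\theta+2=O(n^2\beta^2)=O(n^2\log^{14}n).
\]

For Part~I, let $P$ be a non-empty lattice-free rational polyhedron. Let $\pi$ be the projection along the linear hull $U$ of its recession cone. That cone is generated by integer vectors, and adding a large multiple of their sum to a point of $P+U$ gives a point of $P$. Thus $P+U$ is lattice-free. Consequently $\pi(P)$ is a polytope that misses the lattice $\pi(\Z^n)$. Cuts for $\pi(P)$ pull back to cuts for $P$, so $\pi(P^{(s)})\subseteq\pi(P)^{(s)}$ for every $s$. This proves Part~I.

Part~II follows from monotonicity, since every lattice-free compact convex set is contained in a lattice-free rational polytope.
\end{proof}

For the corollary we adapt the scaling argument used for the cube in \cite{BEHS,ES}.

\begin{proof}[Proof of Corollary~\ref{matrix}]
Let $P:=\{x:Ax\le b\}$ and $P_I:=\conv(P\cap\Z^n)$. By Theorem~\ref{main}.I we may assume that $P_I\ne\emptyset$. We use three known facts.
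\begin{enumerate}[(i)]
\item If $Q$ is a rational polyhedron, then so is $Q'$, and $F'=F\cap Q'$ for each face $F$ of $Q$ \cite[Section~23.1]{Sch}.
\item $P_I$ is described by inequalities whose normals are integer vectors with entries at most $n^{2n}\Delta^n$ in absolute value \cite{CGST}, \cite[Theorem~17.4]{Sch}.
\item If $x^*$ maximizes a linear function on $P$, then some maximizer $z$ on $P\cap\Z^n$ satisfies $\|x^*-z\|_\infty\le n\Delta$ \cite{CGST}, \cite[Theorem~17.2]{Sch}.
\end{enumerate}

Let $u\in\Z^n$, and suppose that $u\T x\le q$ holds on $P^{(s)}$ for an integer $q>h(P_I,u)$. The face of $P^{(s)}$ on which $u\T x=q$ is lattice-free. By (i) it disappears within $t(n)$ rounds, and one more round gives $u\T x\le q-1$. Hence, if $h(P^{(s)},u)\le h(P_I,u)+G$, then the inequality $u\T x\le h(P_I,u)$ becomes valid after at most $1+G(t(n)+1)$ further rounds.

Now let $u$ be one of the normals in (ii). Since $P$ and $P_I$ have the same recession cone, $u\T x$ has a maximizer $x^*$ on $P$. Write $u=\sum_i\lambda_ia_i$, where $\lambda_i\ge0$ and the $a_i$ are linearly independent rows of $A$ whose inequalities are tight at $x^*$. By Cramer's rule, $\lambda_i\le n^{2n+1}\Delta^{n+1}$. Put
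\[
u_j:=\sum_i\lfloor\lambda_i/2^j\rfloor\,a_i.
\]
Then $u_J=o$ for some $J=O(n\log(2n\Delta))$.

Consecutive members $v,\hat v$ of the sequence $u_J,\dots,u_0,u$ satisfy $\hat v=\nu v+r$, where $\nu\in\{1,2\}$ and $r$ is a combination of the $a_i$ with coefficients in $[0,1]$. Both $v\T x$ and $r\T x$ are maximized on $P$ at $x^*$, and $\|r\|_1\le n^2\Delta$. Choose $z$ for the function $v\T x$ as in (iii). Once $v\T x\le h(P_I,v)$ is valid on $P^{(s)}$, every $x\in P^{(s)}$ satisfies
\[
\hat v\T x\le\nu v\T z+r\T x^*=\hat v\T z+r\T(x^*-z)\le h(P_I,\hat v)+n^3\Delta^2.
\]
Therefore $u\T x\le h(P_I,u)$ is valid after $(J+1)\big(1+n^3\Delta^2(t(n)+1)\big)$ rounds.
\end{proof}

\section{Proofs for ellipsoids}\label{lower}

Let $r(w)$ be the supremum of the integers $s\ge0$ such that, in every dimension, every ellipsoid of lattice width at least $2w$ has its center in its $s$-th closure. In dimension zero the center is a lattice point and survives all rounds.

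Rounding lowers the right-hand side of an inequality by less than $1$. So, if $K$ is such an ellipsoid and $\rho\ge1/w$, the closure of its concentric copy of ratio $\rho$ contains the concentric copy of ratio $\rho-1/w$. This shows that
\begin{equation}\label{triv}
r(w)\ge\lfloor w\rfloor.
\end{equation}

To improve on \eqref{triv}, we consider the integer vectors that approximate a normal direction of the ellipsoid. Approximations of a normal also govern the lower bound of \cite{RS}. In our situation they span a subspace of logarithmic dimension, and we pass to lattice flats on which they are constant.

\begin{lemma}\label{rec}
Let $w\ge2$ and $k:=\lceil\log_2w\rceil$, and assume that $w\ge20k$. Then
\[
r(w)\ge\left\lfloor\frac{w}{20k}\right\rfloor r\!\left(\frac{\sqrt w}{2}\right).
\]
\end{lemma}

\begin{proof}
Put $\alpha:=\sqrt{k/w}$, so that $\alpha^2\le\frac1{20}$ and $\alpha\ge2^{-k}$. After an affine change of coordinates, the given ellipsoid is $B$ and the set of integer points is a translate $x_0+\Lambda$ of a lattice. The non-zero vectors of the dual lattice $\Lambda^*$ have length at least $w$.

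Fix an integer $s$ with $0\le s\le r(\sqrt w/2)$. We shall prove that
\begin{equation}\label{shrink}
(\rho-10\alpha^2)B\subseteq(\rho B)^{(s)}\qquad\text{for }\tfrac12\le\rho\le1.
\end{equation}
The lemma follows by applying \eqref{shrink} $\lfloor1/(20\alpha^2)\rfloor$ times, starting from $\rho=1$.

Let $|y|\le\rho-10\alpha^2$, and write $y=|y|u$ with a unit vector $u$. Let $T$ be the linear map that multiplies $u$ by $\alpha$ and fixes $u^\perp$ pointwise. The ellipsoid $Q:=\alpha TB$ has support function $h(Q,a)=\alpha|Ta|$.

A point of $y+\alpha^2B+Q$ has a component of length at most $\rho-8\alpha^2$ along $u$ and a component of length at most $2\alpha$ in $u^\perp$. Since $(\rho-8\alpha^2)^2+4\alpha^2\le\rho^2$, we have
\begin{equation}\label{inside}
y+\alpha^2B+Q\subseteq\rho B.
\end{equation}

Choose linearly independent vectors $a_1,a_2,\ldots\in\Lambda^*$ one at a time, for as long as possible, so that the distance from $Ta_i$ to $\lin\{Ta_1,\dots,Ta_{i-1}\}$ is less than $w/(2\sqrt k)$. The map $T$ multiplies $k$-dimensional volumes by at least $\alpha$. If $k$ vectors could be chosen, Minkowski's first theorem would give
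\[
\alpha\left(\frac{w}{\sqrt k}\right)^k<\left(\frac{w}{2\sqrt k}\right)^k,
\]
contrary to $\alpha\ge2^{-k}$. So the chosen vectors span a subspace $U$ of dimension less than $k$. Because no further vector can be chosen, every $a\in\Lambda^*\setminus U$ satisfies
\begin{equation}\label{wide}
h(Q\cap U^\perp,a)=\min_{b\in U}\alpha|T(a+b)|\ge\frac{\alpha w}{2\sqrt k}=\frac{\sqrt w}{2}.
\end{equation}

Let $L:=\Lambda^*\cap U$ and
\[
N:=\{p\in y+U : a\T(p-x_0)\in\Z\text{ for all }a\in L\}.
\]
The set $N$ is a translate of the dual lattice of $L$. By the transference theorem, its covering radius is at most $k/(2w)=\alpha^2/2$. Proposition~\ref{cover}.I therefore shows that $y$ is a convex combination of points $p\in N$ with $|p-y|\le\alpha^2$. If $U=\{o\}$, this is trivially true.

For each such $p$, the set $p+U^\perp$ is a lattice flat. The non-zero vectors of its dual lattice are the restrictions to $U^\perp$ of the vectors in $\Lambda^*\setminus U$. By \eqref{wide}, the ellipsoid $p+(Q\cap U^\perp)$ has lattice width at least $\sqrt w$ within this flat. Hence $p$ belongs to its $s$-th closure, and \eqref{inside} gives $p\in(\rho B)^{(s)}$. By convexity $y\in(\rho B)^{(s)}$, which proves \eqref{shrink}.
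\end{proof}

\begin{proof}[Proof of Theorem~\ref{ellipsoid}]
Let $\omega:=\liminf_{w\to\infty}\log r(w)/\log w$, possibly infinite. By \eqref{triv} we have $\omega\ge1$, and Lemma~\ref{rec} gives $\omega\ge1+\omega/2$. Hence $\omega\ge2$.
\end{proof}

\begin{proof}[Proof of \eqref{low}]
In $\R^n$ put $R:=\frac12\vol(B)^{-1/n}$, so that $R^2\ge n/(8\pi e)$. By the Minkowski--Hlawka theorem, there is a lattice $\Lambda$ of determinant $1$ whose dual has no non-zero vector of length less than $R$. Since $\vol(RB)<1$, the set $RB+\Lambda$ is not all of $\R^n$. So some translate of $RB$ misses $\Lambda$.

A linear map taking $\Lambda$ onto $\Z^n$ turns this ball into a lattice-free ellipsoid of lattice width at least $2R^2$. By Theorem~\ref{ellipsoid}, its Chv\'atal rank is at least $n^{2-o(1)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALST} J.~Abernethy, C.~Lee, A.~Sinha and A.~Tewari, \emph{Online linear optimization via smoothing}, Proc. COLT 2014.

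\bibitem{AGM} S.~Artstein-Avidan, A.~Giannopoulos and V.~D. Milman, \emph{Asymptotic Geometric Analysis, Part I}, Amer. Math. Soc., 2015.

\bibitem{AW} G.~Averkov and C.~Wagner, \emph{Inequalities for the lattice width of lattice-free convex sets in the plane}, Beitr. Algebra Geom. \textbf{53} (2012), 1--23; arXiv:1003.4365.

\bibitem{Bab} L.~Babai, \emph{On Lov\'asz' lattice reduction and the nearest lattice point problem}, Combinatorica \textbf{6} (1986), 1--13.

\bibitem{Ban} W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem{BEHS} A.~Bockmayr, F.~Eisenbrand, M.~Hartmann and A.~S. Schulz, \emph{On the Chv\'atal rank of polytopes in the 0/1 cube}, Discrete Appl. Math. \textbf{98} (1999), 21--27.

\bibitem{CCH} V.~Chv\'atal, W.~Cook and M.~Hartmann, \emph{On cutting-plane proofs in combinatorial optimization}, Linear Algebra Appl. \textbf{114/115} (1989), 455--499.

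\bibitem{CCT} W.~Cook, C.~R. Coullard and Gy.~Tur\'an, \emph{On the complexity of cutting-plane proofs}, Discrete Appl. Math. \textbf{18} (1987), 25--38.

\bibitem{CGST} W.~Cook, A.~M.~H. Gerards, A.~Schrijver and \'E.~Tardos, \emph{Sensitivity theorems in integer linear programming}, Math. Programming \textbf{34} (1986), 251--264.

\bibitem{DT} D.~Dadush and S.~Tiwari, \emph{On the complexity of branching proofs}, Proc. CCC 2020.

\bibitem{ES} F.~Eisenbrand and A.~S. Schulz, \emph{Bounds on the Chv\'atal rank of polytopes in the 0/1-cube}, Combinatorica \textbf{23} (2003), 245--261.

\bibitem{Gra} D.~R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. \textbf{59} (1984), 600--634.

\bibitem{Gru} P.~M. Gruber, \emph{Convex and Discrete Geometry}, Springer, 2007.

\bibitem{KL} R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

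\bibitem{LRR} B.~Letwin, V.~Reis and T.~Rothvoss, \emph{Strongly log-concave measures and lattices}, arXiv:2610.29238 (2026).

\bibitem{RR} V.~Reis and T.~Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, Proc. FOCS 2023.

\bibitem{RS} T.~Rothvoss and L.~Sanit\`a, \emph{0/1 polytopes with quadratic Chv\'atal rank}, Oper. Res. \textbf{65} (2017), 212--220.

\bibitem{Sch} A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986.

\end{thebibliography}

\end{document}
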